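\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{coro}{Corollary}[section]
\numberwithin{equation}{section}
\def\R{\mathbb{R}}
\def\HH{\mathbb{H}}
\def\la{\langle}
\def\ra{\rangle}
\def\p{\partial}
\def\e{\epsilon}
\def\tr{{\rm tr}}
\def\W{\mathcal{W}}
\def\E{\mathcal{E}}
\def\D{\mathcal{D}}
\def\B{\mathcal{B}}
\def\hg{\hat g}
\def\tg{\tilde g}
\def\fh{\mathfrak{h}}

\begin{document}
\title[Stability of positive mass theorems]{Stability of the hyperbolic and spacetime positive mass theorems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Given a compact $3$-dimensional initial data set satisfying the strict dominant energy condition, we show that the Wang-Yau energy of its boundary controls the distance of the data from a slice of $\R^{3,1}$, outside a region of small boundary area. The constants do not depend on the observer. Minimizing over observers on large spheres, we obtain two stability theorems which assume no symmetry and no further curvature bound. After a region of small boundary area is removed, an asymptotically hyperbolic $3$-manifold with scalar curvature at least $-6$ and small mass is Gromov-Hausdorff close to $\HH^3$ about its center, and satisfies an integral estimate at all distances from the center. Likewise, an asymptotically flat initial data set with small mass $\sqrt{E^2-|P|^2}$ is close to a graph in $\R^{3,1}$, however large $E$ may be.
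\end{abstract}

\maketitle

\section{Introduction}

Wang and Yau \cite{wy} attach an energy $E(\Sigma,X,T_0)$ to a spacelike sphere $\Sigma$, an isometric embedding $X$ of $\Sigma$ into $\R^{3,1}$, and an {\it observer} $T_0=(\sqrt{1+|a|^2},a)$. For embeddings into $\R^3$, Miao, Tam and Xie \cite{mtx} placed this energy between two linear functions of the observer:
\begin{equation}\label{mtx}
-\la T_0,\W\ra\le E(\Sigma,X,T_0)\le-\la T_0,\W\ra+C_\Sigma\sqrt{1+|a|^2}.
\end{equation}
On large coordinate spheres, $C_\Sigma\to0$ and the vector $\W$ tends to the ADM energy-momentum. So the mass $m=\sqrt{E^2-|P|^2}$ is the infimum of the energies that observers measure on large spheres. It follows that an estimate in terms of $E(\Sigma,X,T_0)$, with constants independent of $\Sigma$ and $T_0$, yields an estimate in terms of $m$. We use the large sphere limit, for a fixed observer, in Section 3. Our subject is the {\it stability} of the positive mass theorem: if the mass is small, must the data be close to the model?

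Arbitrary geometry can be hidden behind a thin neck, so some region has to be discarded. For asymptotically flat $3$-manifolds of nonnegative scalar curvature, Huisken and Ilmanen \cite{hi} conjectured that one obtains Gromov-Hausdorff convergence to $\R^3$ after removing regions whose boundary area tends to zero. Dong and Song \cite{ds} proved this, and G. Wang and Zhang \cite{wz} recently extended it to all dimensions.

For the hyperbolic and the spacetime positive mass theorems, the results we know of need additional hypotheses. In the hyperbolic case, stability was proved outside a compact set in \cite{dgs}, and under assumptions on inverse mean curvature flow in \cite{al}. It was proved for graphs in \cite{cgp}, and in spherical symmetry by Sakovich and Sormani \cite{ss}, who posed the general problem. For initial data sets, Bryden, Khuri and Sormani \cite{bks} formulated the problem and solved it in spherical symmetry. We treat both problems in dimension three, in the topology of \cite{ds}.

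More precisely, let $(M,g,k)$ be an initial data set with
$$16\pi\mu=R_g+(\tr k)^2-|k|^2,\qquad 8\pi J={\rm div}(k-(\tr k)g).$$
The dominant energy condition is $\mu\ge|J|$. For a function $f$, put
\begin{equation}\label{not}
w=\sqrt{1+|\nabla f|^2},\quad v=\frac{\nabla f}{w},\quad h=\frac{\nabla^2f}{w},\quad \hg=g+df^2 .
\end{equation}
The graph of $f$ in the spacetime $-dt^2+\hg$ has metric $g$ and second fundamental form $h$. Thus the data are locally a slice of $\R^{3,1}$ when $\hg$ is flat and $h=k$. Let $g_0$ be the Euclidean metric. Our main estimate, Theorem \ref{main}, contains the following:

{\it Suppose $\mu>|J|$ on a compact domain with boundary $\Sigma$, the pair $(X,T_0)$ is admissible, and $\E>E(\Sigma,X,T_0)$. For small $\delta>0$ there is a region $Z$ with $|\p Z|\le C\delta^{-4}\E^2$, outside which, and away from a thin collar of $\Sigma$, there are a function $f$ and an embedding $u$ into $\R^3$ with
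\begin{equation}\label{introest}
|u^*g_0-\hg|_{\hg}\le C\delta,\qquad \int|h-k|^2_{\hg}\,dV_{\hg}\le C\E .
\end{equation}
The constant $C$ is universal.}

A first application, which combines this with the large sphere limit \eqref{lim}, is Theorem \ref{flat}:

{\it For asymptotically flat data with $\mu\ge|J|$, the same estimates hold on every compact set with any $\E>m$. Along a sequence with $m\to0$, the metrics $\hg$ converge to $\R^3$ in the pointed measured Gromov-Hausdorff sense, and $h-k\to0$ in $L^2$.}

A second application is Theorem \ref{hyp}:

{\it Let $(M_j,g_j)$ be asymptotically hyperbolic $3$-manifolds with $R_{g_j}\ge-6$ and masses tending to zero. There are compact sets $Z_j$ with $|\p Z_j|\to0$ such that $(M_j\setminus Z_j,g_j)$, based at its center, converges to $\HH^3$ in the pointed measured Gromov-Hausdorff sense.}

Every asymptotically hyperbolic manifold looks like $\HH^3$ far out, so the choice of base point matters. The center is where the function $f$ in \eqref{introest} is least. The same $f$ satisfies the global estimate \eqref{hypint}, which forces smooth limits taken away from the center to be hyperbolic too.

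The work closest in method is that of Allen, Bryden, Kazaras and Khuri \cite{abkk}. They apply the area estimate of \cite{ds} on Jang graphs, in both asymptotic regimes, to prove a Penrose inequality with a nonsharp constant. Step 3 in our proof of Theorem \ref{main} is that area estimate, and Steps 1 and 2 follow \cite{sy,st,ly,wy}. What we add is the quasilocal estimate for all admissible observers, the control of $h-k$ on the remaining region, and the passage from the almost flat metric $\hg$ back to the hyperbolic metric.

Two questions are not answered here. We do not treat the intrinsic flat formulations in \cite{ss,bks}. In the hyperbolic case, we do not prove Gromov-Hausdorff convergence at base points that drift away from the center.

\section{Estimates by the Wang-Yau quasilocal energy}

All $3$-manifolds are smooth, connected and oriented. Unless stated otherwise, $C$ and $\delta_0$ denote universal positive constants, with $\delta_0$ small. Distances in an open subset are always those of the induced length metric.

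Let $(\Omega,g,k)$ be a compact initial data set with $\mu>|J|$. Assume that $\Sigma=\p\Omega$ is a sphere with metric $\sigma$ and outward mean curvature $H>|\tr_\Sigma k|$. Let $\tau=-\la X,T_0\ra$, and assume that $\hat\sigma=\sigma+d\tau^2$ has positive Gaussian curvature. Denote by $\hat H_0$ the mean curvature of its isometric embedding in $\R^3$. We recall three facts.

\begin{enumerate}
\item[(J1)] The problems $\tr_{\hg}(h-k)=\e f$, $f|_\Sigma=\tau$, have smooth solutions for small $\e>0$. A subsequence converges as $\e\to0$ to a solution $f$ of Jang's equation $\tr_{\hg}(h-k)=0$ on a connected open set $U\supset\Sigma$. The manifold $(U,\hg)$ is complete and has finitely many ends, each smoothly asymptotic to a product cylinder over a closed surface. See \cite[Proposition 4]{sy}, \cite[Section 4]{wy} and \cite{aem}.
\item[(J2)] With $q=(h-k)(v,\cdot)$, the identity of Schoen and Yau \cite{sy} reads
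$$R_{\hg}=\D+|q|^2_{\hg}-2\,{\rm div}_{\hg}q,\qquad
\D:=16\pi(\mu-J(v))+|h-k|^2_{\hg}+|q|^2_{\hg}.$$
\item[(J3)] Let $\hat H$ and $\hat\nu$ be the mean curvature and outward normal of $\Sigma$ in $\hg$, and let $\fh=\hat H-q(\hat\nu)$. By \cite[Sections 2--4]{wy},
$$\frac1{8\pi}\int_\Sigma(\hat H_0-\fh)\,dA_{\hat\sigma}\le E(\Sigma,X,T_0).$$
If $\tau=0$, then $\fh\ge\sqrt{H^2-(\tr_\Sigma k)^2}$ and $E(\Sigma,X,T_0)$ is the Liu-Yau mass \cite{ly}.
\end{enumerate}

We call $(X,T_0)$ {\it admissible} if, in addition, $\fh>0$. Unlike \cite{wy}, we allow $U\ne\Omega$.

A compact set $Y\subset\R^3$ with $C^1$ boundary is {\it outward minimizing} if no bounded set containing it has smaller perimeter. We write
$$b=g_0-\big(d\sqrt{1+|y|^2}\big)^2$$
for the hyperbolic metric on $\R^3$, and $B_\rho=\{|y|<\rho\}$. The next lemma replaces the second excision in \cite{ds}.

\begin{lem}\label{hull}
\begin{enumerate}
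\item[(i)] Let $Y_0\subset\R^3$ be compact. Suppose $\p Y_0$ lies in a finite union of $C^1$ surfaces and has area less than $A$. Then $Y_0$ lies in the interior of an outward minimizing set $Y$ with $|\p Y|\le CA$.
\item[(ii)] Let $Y_j$ be outward minimizing with $|\p Y_j|\to0$. Let $d$ be the distance of $g_0$ or of $b$, and fix $\rho$. Then any $x,y\in B_\rho\setminus Y_j$ are joined in $B_{\rho+1}\setminus Y_j$ by a path whose length, in the same metric, is at most $d(x,y)+o(1)$. The error is uniform in $x,y$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) For small $s$, the $s$-neighborhood of $\p Y_0$ has volume at most $3sA$. Mollify the indicator function of the $s/2$-neighborhood of $Y_0$ at scale $s/4$. The coarea formula gives a smooth neighborhood $Y_1$ of $Y_0$ with $|\p Y_1|\le CA$. Let $Y$ minimize perimeter among bounded sets containing $Y_1$. Its boundary is $C^{1,1}$ by \cite[Theorem 1.3]{hi}.

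(ii) Let $F(x,s)$ be the intrinsic Euclidean ball of radius $s$ about $x$ in $\R^3\setminus Y_j$, and $V(s)$ its volume. Compare $Y_j$ with $Y_j\cup F(x,s)$. For almost every $s$, this shows that at most half of the perimeter of $F(x,s)$ lies on $\p Y_j$. By the coarea formula the perimeter is therefore at most $2V'(s)$. The isoperimetric inequality gives $V^{2/3}\le CV'$, so $V(s)\ge s^3/C$.

By Crofton's formula, the pairs of points of $B_{\rho+1}$ whose geodesic segment meets $\p Y_j$ have measure at most $C(\rho)|\p Y_j|$. For $b$, apply the formula in the Klein model. Choose $s_j\to0$ with $|\p Y_j|=o(s_j^6)$. Then some point of $F(x,s_j)$ is joined to some point of $F(y,s_j)$ by a geodesic segment missing $Y_j$. Since $b\le g_0$, this gives a path of length at most $d(x,y)+4s_j$.
\end{proof}

\begin{thm}\label{main}
Let $(X,T_0)$ be admissible, $\E>E(\Sigma,X,T_0)$ and $0<\delta<\delta_0$. Let $K$ be a compact subset of the interior of $\Omega$. Then $\E>0$, and one can attach an end to $U$ along $\Sigma$ to obtain a manifold $(N,\gamma)$ with $\gamma=\hg$ on $K\cap U$, for which the following hold.

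\begin{enumerate}
\item[(i)] There are an open set $G\subset N$, an outward minimizing set $Y\subset\R^3$ and a diffeomorphism $u:G\to\R^3\setminus Y$ with
$$|u^*g_0-\gamma|_\gamma\le C\delta .$$
The map $u$ extends smoothly across $\p G$, and $G\cap\Omega$ has compact closure in $U$.
\item[(ii)] The compact set $Z=\Omega\setminus G$ satisfies
$$|\p Z|_g+|\p Y|\le C\delta^{-4}\E^2 ,$$
where $\p Z$ includes $Z\cap\Sigma$. Moreover,
\begin{equation}\label{vol}
{\rm Vol}_{\hg}(K\setminus Z)\le C\big(|\Sigma|_{\hat\sigma}+\delta^{-4}\E^2\big)^{3/2}.
\end{equation}
\item[(iii)] We have
\begin{gather}
\int_{K\setminus Z}\big(\D+|\hat\nabla^2u|_{\hg}^2\big)\,dV_{\hg}\le C\E,\label{l2}\\
\int_{K\setminus Z}\sqrt{\mu^2-|J|^2}\,dV_g\le(1+C\delta)\E.\label{rest}
\end{gather}
\end{enumerate}
\end{thm}

\begin{proof}
{\it Step 1: a coercive quadratic form.} Let $\hat\sigma_s$ be the metrics of the parallel surfaces of $(\Sigma,\hat\sigma)\subset\R^3$. Since $\fh>0$, Shi and Tam \cite{st} give a scalar flat, asymptotically flat metric $\psi^2ds^2+\hat\sigma_s$ on $\Sigma\times[0,\infty)$. Its boundary has mean curvature $\fh$, and its mass satisfies
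$$m_0\le\frac1{8\pi}\int_\Sigma(\hat H_0-\fh)\,dA_{\hat\sigma}<\E .$$
Attach this end to $U$ to form $N$.

As $\mu>|J|$ on the compact set $\Omega$, we have $\D\ge c_0$ for some $c_0>0$. Let $\zeta$ vanish far out on the cylindrical ends. Integrate (J2) by parts and use $|q|^2\zeta^2+4\zeta\la q,d\zeta\ra\ge-4|d\zeta|^2$. This gives
\begin{equation}\label{weak}
\int_{N\setminus\Sigma}\big(4|d\zeta|^2+R\zeta^2\big)+2\int_\Sigma(\hat H-\fh)\zeta^2\ge\int_U\D\zeta^2 .
\end{equation}
We smooth the metric in a thin collar of $\Sigma$ disjoint from $K$, as in \cite[Proposition 3.1]{miao}. The smoothed metrics converge uniformly. Their scalar curvature in the collar is a bounded term plus an approximation of $2(\hat H-\fh)$ times the delta function of $\Sigma$. The error in \eqref{weak} is thus $o(1)$ times the squared $H^1$ norm of $\zeta$ on a fixed collar. Because $\D\ge c_0$, it can be absorbed. We obtain a smooth metric $\gamma$ with
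\begin{equation}\label{weak2}
\int_N\big(5|d\zeta|^2+R_\gamma\zeta^2\big)\ge(1-\delta)\int_U\D\zeta^2 .
\end{equation}

Let $z$ be the height along the cylindrical ends. Let $N_L$ and $U_L$ be obtained by cutting these ends at $z=L$. Testing \eqref{weak} far out on an end shows that its limiting cross-section $S$ satisfies
$$\int_S(4|d\zeta|^2+R_S\zeta^2)\ge c_0\int_S\zeta^2.$$
The outward mean curvature $H_L$ of $\p N_L$ tends to zero. Hence, for large $L$ and for $\zeta$ on $N_L$ supported in $\{z\ge L/2\}$,
\begin{equation}\label{cyl}
\int_{N_L}\big(5|d\zeta|^2+R_\gamma\zeta^2\big)+2\int_{\p N_L}H_L\zeta^2\ge\frac{c_0}2\int_{N_L}\zeta^2 .
\end{equation}
Choose $\chi_1,\chi_2$ with $\chi_1^2+\chi_2^2=1$ and $|d\chi_i|\le C/L$, such that $\chi_2$ is supported in $\{z\ge L/2\}$ and $\chi_1=0$ for $z\ge3L/4$. Apply \eqref{weak2} to $\chi_1\zeta$ and \eqref{cyl} to $\chi_2\zeta$. The error is $O(L^{-2})\int_{\{z\ge L/2\}}\zeta^2$, which is absorbed for large $L$. Therefore
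\begin{equation}\label{form}
\begin{split}
\B(\zeta):={}&\int_{N_L}\big(8|d\zeta|^2+R_\gamma\zeta^2\big)+2\int_{\p N_L}H_L\zeta^2\\
\ge{}&3\int_{N_L}|d\zeta|^2+(1-\delta)\int_{U_{L/2}}\D\zeta^2 .
\end{split}
\end{equation}
No decay of $\zeta$ is needed on the asymptotically flat end, where $R_\gamma=0$.

{\it Step 2: a conformal change.} By \eqref{form}, $\B$ has a unique minimizer $\phi$ among functions tending to $1$ at infinity. It equals $|\phi|$, and it solves
$$8\Delta\phi=R_\gamma\phi\ \text{ in }N_L,\qquad 4\p_\nu\phi+H_L\phi=0\ \text{ on }\p N_L .$$
So $\phi>0$ by the maximum principle. The metric $\tg=\phi^4\gamma$ is scalar flat and has minimal boundary. Integration by parts shows that its mass is $\tilde m=m_0-\B(\phi)/16\pi$.

Let $N'$ be the exterior region of $(N_L,\tg)$ given by \cite[Lemma 4.1]{hi}. It is diffeomorphic to $\R^3$ minus finitely many balls, it has minimal boundary, and its interior is an open subset of $N_L$. Let $u^1,u^2,u^3$ be the harmonic functions on $N'$ which satisfy the Neumann condition and are asymptotic to the coordinate functions. By \cite{bkks},
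\begin{equation}\label{bkks}
16\pi\tilde m\ge\int_{N'}\frac{|\tilde\nabla^2u^i|^2}{|\tilde\nabla u^i|}\,dV_{\tg},\qquad i=1,2,3 .
\end{equation}
In particular $\tilde m\ge0$. It follows that $\E>0$, $\tilde m\le\E$ and $\B(\phi)\le16\pi\E$.

By \eqref{form}, $\int_{U_{L/2}}\phi^2$ is bounded independently of $L$. Hence each cylindrical end contains a band of unit width, below height $L/2$, on which $\int\phi^2=O(1/L)$. By local elliptic estimates, we may fix $L$ so that $\phi<1/2$ on a cross-section of every such end below height $L/2$.

{\it Step 3: a level set of small area.} Here we follow \cite{ds}, and measure everything in $\tg$. Let $\Gamma=(\la du^i,du^l\ra)_{i,l}$ and
$$Q=\big(|\Gamma-I|^2+(\phi-1)^2\big)^{1/2}.$$
Then $Q\to0$ at infinity. On $\p N'$ the three gradients are tangential, so $\Gamma$ is singular and $Q\ge1$. By \eqref{form} and \eqref{bkks},
\begin{equation}\label{Q}
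\int_{\{Q\le\delta\}}\big(|\tilde\nabla^2u|^2+|d\phi|^2+|dQ|^2\big)\le C\E .
\end{equation}
For $t\le\delta$, let $G_t$ be the unbounded component of $\{Q<t\}$, and let $A(t)=|\p G_t|$. By Step 2, $G_t$ does not reach height $L/2$. On $\overline{G_\delta}$, the map $u=(u^1,u^2,u^3)$ is an orientation preserving local diffeomorphism with $|u^*g_0-\tg|\le\delta$.

For regular values $s<t$, put $D=\overline{G_t}\setminus G_s$, and let $n(y)$ count the preimages of $y$ in $D$. The function $n$ is integer valued, and its total variation is at most $C|\p D|$. The Sobolev inequality gives
$${\rm Vol}(D)\le C\int n\le C\int n^{3/2}\le C\big(A(s)+A(t)\big)^{3/2}.$$
By the coarea formula and \eqref{Q},
$$\int_s^tA\le\int_D|dQ|\le C\E^{1/2}\big(A(s)+A(t)\big)^{3/4}.$$
So $\Theta(s)=\int_{3\delta/4-s}^{3\delta/4+s}A$ satisfies $\Theta^{4/3}\le C\E^{2/3}\Theta'$ for almost every $s\in(0,\delta/4)$. Integrating over $[\delta/8,\delta/4]$ yields $\Theta(\delta/8)\le C\delta^{-3}\E^2$. Hence there is a regular value $t\in(\delta/2,\delta)$ with
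$$A(t)\le C\delta^{-4}\E^2 .$$

{\it Step 4: conclusion.} The map $u$ is proper on $\overline{G_t}$. The number of preimages of a point is locally constant off $u(\p G_t)$, and it is $1$ near infinity. So $u$ is a diffeomorphism over the unbounded component of $\R^3\setminus u(\p G_t)$. Apply Lemma \ref{hull}(i) to the complement of this component to obtain $Y$. Let $G$ be the preimage of $\R^3\setminus Y$ in $G_t$. This proves (i), and $|\p Y|+|\p G|_\gamma\le C\delta^{-4}\E^2$.

The set $\p Z$ lies in $(\p G\cap\Omega)\cup(\Sigma\setminus G)$. Every $s$-line of the attached end eventually enters $G$. So $\Sigma\setminus G$ is covered by the projection of $\p G$ along these lines. This projection does not increase area in the Shi-Tam metric, because $\hat\sigma_s\ge\hat\sigma$. Since $g\le\hg$, the area bound in (ii) follows. The isoperimetric inequality for $u(G\cap\Omega)$ gives \eqref{vol}.

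On $K\cap G$ we have $|\phi-1|<\delta$ and $|\hat\nabla^2u|\le C(|\tilde\nabla^2u|+|d\phi|)$. Thus \eqref{l2} follows from \eqref{form} and \eqref{Q}. Finally, $dV_{\hg}=w\,dV_g$, and minimizing over the observer $(w,\nabla f)$ at each point gives
$$w\,(\mu-J(v))=\mu\sqrt{1+|\nabla f|^2}-J(\nabla f)\ge\sqrt{\mu^2-|J|^2}.$$
Together with \eqref{form}, this proves \eqref{rest}.
\end{proof}

\begin{coro}\label{gh}
Apply Theorem \ref{main} to a sequence with $\E_j\to0$ and $\delta_j=\E_j^{1/4}$. Let $x_j\in K_j\setminus Z_j$ be points whose $\hg_j$-distance from $U_j\setminus K_j$ tends to infinity, and translate so that $u_j(x_j)=0$. Then, for every $\rho$, we have $u_j^{-1}(B_\rho\setminus Y_j)\subset K_j$ for large $j$. Moreover $(K_j\setminus Z_j,\hg_j,x_j)$ converges to $\R^3$ in the pointed measured Gromov-Hausdorff sense.
\end{coro}

\begin{proof}
We have $|\p Y_j|\le C\E_j\to0$. By Lemma \ref{hull}(ii), points of $u_j^{-1}(B_\rho\setminus Y_j)$ are joined to $x_j$ in $G_j$ by paths of length at most $\rho+o(1)$. These paths stay in $K_j$. The same lemma and Theorem \ref{main}(i) show that, on bounded sets, $u_j$ changes distances by $o(1)$ and volumes by a factor $1+o(1)$. Since ${\rm Vol}(Y_j)\to0$, the claim follows.
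\end{proof}

\section{Large spheres at spatial infinity}

In this section, $(M,g,k)$ is complete, has one end, and satisfies $\mu\ge|J|$. We assume that $\mu$ and $J$ are integrable, and that on the end
\begin{equation}\label{af}
g-g_0=O_3(|x|^{-1}),\qquad k=O_2(|x|^{-2}).
\end{equation}
Let $\Omega_r$ be the compact region bounded by $S_r=\{|x|=r\}$. Let $X_r$ be the isometric embedding of $S_r$ into $\R^3$ given by \cite[Lemma 2.3]{fst}. It satisfies $|X_r-x|=O(1)$, and after rescaling by $1/r$ it converges to the standard embedding in $C^{2,\alpha}$. By \cite[Theorem 3.1]{mtx}, which refines the limit computed in \cite{wy3},
\begin{equation}\label{lim}
E(S_r,X_r,T_0)=\sqrt{1+|a|^2}\,\big(E+o(1)\big)+\la a,P\ra
\end{equation}
as $r\to\infty$, uniformly in $a$. Here $(E,P)$ is the ADM energy-momentum. The positive mass theorem gives $E\ge|P|$, and so
\begin{equation}\label{inf}
m=\sqrt{E^2-|P|^2}=\inf_{a}\big(\sqrt{1+|a|^2}\,E+\la a,P\ra\big).
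\end{equation}

We first make the energy condition strict on $\Omega_r$. Solve $\Delta\varrho=-1$ with $\varrho=0$ on $S_r$, and let $\varphi=1-e^{-\Lambda\varrho}$. For large $\Lambda$ we have $\Delta\varphi+|k||\nabla\varphi|<0$ on $\Omega_r$. The data $(g_t,k_t)=(e^{2t\varphi}g,e^{t\varphi}k)$ satisfy
$$16\pi e^{2t\varphi}(\mu_t-|J_t|)\ge16\pi(\mu-|J|)-4t\big(\Delta\varphi+|k||\nabla\varphi|\big)-2t^2|\nabla\varphi|^2 .$$
This is positive for small $t>0$. The metric of $S_r$ is unchanged.

\begin{lem}\label{adm}
Fix $T_0$. If $r$ is large, and $t>0$ is small depending on $r$, then $(X_r,T_0)$ is admissible for $(\Omega_r,g_t,k_t)$.
\end{lem}

\begin{proof}
Constants here may depend on $M$ and $a$. We take $t$ so small that \eqref{af} holds on $\Omega_r$ with uniform constants. Put $s=|x|$ and $\ell=-\la a,x\ra$, so that $\tau-\ell=O(1)$ on $S_r$. For $c\in(0,1)$ and $r_0\le s\le r$, let
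$$\beta(s)=\int_s^r\big((s'/r_0)^{2c}-1\big)^{-1/2}ds'.$$
Then $\beta''=c|\beta'|(1+\beta'^2)/s$, $|\beta'|\ge r_0/s$, and $\beta'(r_0)=-\infty$.

Form the quantities \eqref{not} for the function $\ell+\beta$. Since $|d(\ell+\beta)|_{\hg}<1$, we have $(1+\beta'^2)|ds|^2_{\hg}\le C$. Also $\tr_{\hg}(g_0-ds^2)\ge1/2$ when $r_0$ is large. Therefore
\begin{align*}
w\,\tr_{\hg}(h-k_t)&=\beta''|ds|^2_{\hg}+\frac{\beta'}s\tr_{\hg}(g_0-ds^2)+O(s^{-2})(1+|\beta'|)\\
&\le-\frac{|\beta'|}{4s},
\end{align*}
provided $c$ is small and $r_0$ is large, both independently of $r$.

Thus $\ell+\beta+C$ is a strict supersolution of the regularized equation in (J1) for small $\e$. Its slope is infinite on $S_{r_0}$, so its difference with a solution has no minimum there. In the same way $\ell-\beta-C$ is a subsolution. The maximum principle gives
$$|f-\ell|\le\beta+C\le Cr^{1-c}\qquad\text{on }\{r_0\le|x|\le r\}.$$

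Now rescale by $1/r$. On $\{1/2\le|x|\le1\}$ the data converge to $(g_0,0)$ and $f$ converges uniformly to $\ell$. The boundary values converge in $C^{2,\alpha}$. The boundary and interior gradient estimates for Jang's equation \cite{wy,aem}, followed by the usual elliptic estimates, give $f\to\ell$ in $C^2$ near the unit sphere. Hence the curvature of $\hat\sigma$ and the function $\fh$ converge to the Gaussian and mean curvatures of the ellipsoid $\{(x,\ell(x)):|x|=1\}$ in the graph of $\ell$. Both limits are positive.
\end{proof}

\begin{thm}\label{flat}
\begin{enumerate}
\item[(i)] Let $\E>m$ and $0<\delta<\delta_0$, and let $K\subset M$ be compact. There are a compact set $Z\subset M$, a function $f$ on $K\setminus Z$, and an embedding $u:K\setminus Z\to\R^3$ such that
\begin{gather*}
|\p Z|_g\le C\delta^{-4}\E^2,\qquad|u^*g_0-\hg|_{\hg}\le C\delta,\\
\int_{K\setminus Z}|h-k|^2_{\hg}\,dV_{\hg}\le C\E,\qquad
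\int_{K\setminus Z}\sqrt{\mu^2-|J|^2}\,dV_g\le(1+C\delta)\E .
\end{gather*}
\item[(ii)] Let $(M_j,g_j,k_j)$ have masses $m_j\to0$, and let $K_j\subset M_j$ be compact. Then $Z_j$ and $f_j$ can be chosen so that $|\p Z_j|\to0$ and $\|h_j-k_j\|_{L^2(K_j\setminus Z_j,\hg_j)}\to0$, and so that
$$(K_j\setminus Z_j,\hg_j,x_j)\to\R^3$$
in the pointed measured Gromov-Hausdorff sense for all $x_j\in K_j\setminus Z_j$ with $d_{g_j}(x_j,M_j\setminus K_j)\to\infty$.
\end{enumerate}
\end{thm}

\begin{proof}
By \eqref{lim} and \eqref{inf}, there is an observer $T_0$ with $E(S_r,X_r,T_0)<\E$ for all large $r$. This holds even if $(E,P)$ is null. Fix $r$ so large that Lemma \ref{adm} applies and $K$ lies in the interior of $\Omega_r$. For small $t$, the energy of $(g_t,k_t)$ is still less than $\E$. Theorem \ref{main} then gives (i) for $(g_t,k_t)$, with constants that do not depend on $T_0$.

We return to $(g,k)$, keeping $f$, $u$ and $Z$. Uniformly in $f$,
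$$\hg=(1+O(t))\hg_t,\qquad h-k=(1+O(t))(h_t-k_t)+O(t).$$
The last error is small in the norm of $g$, and hence in that of $\hg$. By \eqref{vol}, its square integral over $K\setminus Z$ tends to zero with $t$. The densities $\mu_t$ and $J_t$ converge uniformly. This proves (i). Part (ii) follows from Corollary \ref{gh}, because $\hg_j\ge g_j$.
\end{proof}

\section{Large spheres at hyperbolic infinity}

A complete manifold $(M,g)$ with one end is {\it asymptotically hyperbolic}, in the sense of X. Wang \cite{xw}, if it is conformally compact and on the end
$$g=\frac{dr^2}{1+r^2}+r^2\Big(\sigma_0+\frac{\mathbf m}{3r^3}+O(r^{-4})\Big).$$
Here $\sigma_0$ is the unit round metric, $\mathbf m$ is a symmetric tensor on $S^2$, and the expansion may be differentiated. The energy-momentum is
$$(E,P)=\frac1{16\pi}\int_{S^2}(\tr_{\sigma_0}\mathbf m)\,(1,\vartheta)\,dA_{\sigma_0}(\vartheta).$$
It transforms as a vector of $\R^{3,1}$ when the chart at infinity is changed, and every proper orthochronous Lorentz transformation is realized \cite{xw}. If $R_g\ge-6$, it is future causal or zero. The charts now play the role of observers. As in \eqref{inf}, the mass $m=\sqrt{E^2-|P|^2}$ is the infimum of $E$ over all charts.

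Take $k=g$, so that $16\pi\mu=R_g+6$ and $J=0$. On the coordinate sphere $S_r$,
$$H^2-4=\frac4{r^2}-\frac{2\,\tr_{\sigma_0}\mathbf m}{r^3}+O(r^{-4}).$$
The metric of $S_r$ differs from a round one by a relative error $O(r^{-3})$. By \cite{ni}, its embedding $X_r$ in $\R^3$ has mean curvature $H_0=2/r+O(r^{-4})$. Hence, for $T_0=(1,0)$,
\begin{equation}\label{lyl}
E(S_r,X_r,T_0)=\frac1{8\pi}\int_{S_r}\big(H_0-\sqrt{H^2-4}\big)\,dA\longrightarrow E .
\end{equation}

\begin{thm}\label{hyp}
Let $(M_j,g_j)$ be asymptotically hyperbolic with $R_{g_j}\ge-6$ and masses $m_j<\E_j$, where $\E_j\to0$. There are compact sets $K_j\subset M_j$, which may be taken to contain any prescribed compact sets, and compact sets $Z_j\subset M_j$ with $|\p Z_j|\to0$, for which the following hold.
\begin{enumerate}
\item[(i)] On $K_j\setminus Z_j$ there are functions $f_j$ and embeddings $u_j$ into $\R^3$ such that $\sup|u_j^*g_0-\hg_j|_{\hg_j}\to0$ and
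\begin{equation}\label{hypint}
\int_{K_j\setminus Z_j}\Big(|\nabla v_j-g_j+v_j\otimes v_j|^2_{g_j}+R_{g_j}+6\Big)\,w_j\,dV_{g_j}\le C\E_j .
\end{equation}
\item[(ii)] There are points $x_j\in K_j\setminus Z_j$ with $f_j(x_j)-\inf f_j\to0$ such that
$$(M_j\setminus Z_j,g_j,x_j)\to\HH^3$$
in the pointed measured Gromov-Hausdorff sense. Moreover $u_j(x_j)\to0$, and $|u_j^*b-g_j|_{g_j}\to0$ uniformly on $\{|u_j|\le\rho_j\}$ for some $\rho_j\to\infty$.
\item[(iii)] Let $\iota_j$ be any embeddings of a fixed $3$-manifold into $K_j$. Suppose $\iota_j^*g_j$ converges locally in $C^2$ to a smooth metric $g$, and the volume of $\iota_j^{-1}(Z_j)$ tends locally to zero. Then $g$ has constant curvature $-1$.
\end{enumerate}
\end{thm}

\begin{proof}
(i) Choose a chart on $M_j$ in which $E<\E_j$. Choose $r_j'\ge1$ so that $g_j$ is within a factor $2$ of the hyperbolic metric outside $S_{r_j'}$. By \eqref{lyl}, we can choose $r_j$ so that the energy of $S_{r_j}$ is less than $\E_j$ and the distance from $S_{r_j'}$ to $S_{r_j}$ exceeds $j+1$. We also require that the region $\Omega_j$ bounded by $S_{r_j}$ contain the prescribed compact set in its interior.

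Let $k_j=\lambda_jg_j$, with $\lambda_j>1$ close to $1$. Then $\mu>0=|J|$, the pair $(X_{r_j},(1,0))$ is admissible by (J3), and its energy is less than $\E_j$. Let $f_j$ be the solution given by (J1), with $\tau=0$. At a positive interior maximum of a regularized solution we would have $\e f\le-3\lambda_j$. Hence
\begin{equation}\label{neg}
f_j\le0 .
\end{equation}
Let $K_j$ be $\Omega_j$ minus a thin collar, of width less than $1$, on which $f_j\ge-1$. Apply Theorem \ref{main} with $\delta_j=\E_j^{1/4}$.

We drop the index $j$ in computations. Differentiating $v$ gives $\nabla_\xi v=\hg^{-1}h(\xi,\cdot)$. Since $\hg^{-1}=g^{-1}-v\otimes v$,
$$|\nabla v-\lambda(g-v\otimes v)|^2_g\le|h-k|^2_{\hg}+|q|^2_{\hg}.$$
Also $16\pi\mu\ge R_g+6$. The bound \eqref{vol} does not depend on $\lambda_j$. We may therefore assume that $\lambda_j\to1$ and $(\lambda_j-1)^2{\rm Vol}_{\hg_j}(K_j\setminus Z_j)\le\E_j$. Now \eqref{hypint} follows from \eqref{l2}.

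(ii) We first find all limits of $f_j$. Let $x_j$ be any points as in Corollary \ref{gh}. Use $y=u_j$ as coordinates, with $u_j(x_j)=0$, and let $\xi_j=\p f_j/\p y$. From \eqref{not},
$$\hat\nabla^2f=\frac hw=\frac{\lambda(\hg-df^2)+(h-k)}w,\qquad\frac1{w^2}=1-|df|^2_{\hg}.$$
In these coordinates $\hat\nabla^2f=\p^2f+\sum_i\xi_i\hat\nabla^2u^i$. By \eqref{l2} and Theorem \ref{main}(i), we get $|\xi_j|\le1+o(1)$ and
\begin{equation}\label{ode}
\p\xi_j=F(\xi_j)+e_j,\qquad F(\xi)=(1-|\xi|^2)_+^{1/2}(I-\xi\otimes\xi),
\end{equation}
where $e_j\to0$ in $L^2(B_\rho\setminus Y_j)$ for every $\rho$.

Extend $\xi_j$ by zero to $Y_j$. The extensions are locally bounded in $BV$, and the total variation of their jumps tends to zero because $|\p Y_j|\to0$. So a subsequence converges in $L^1_{loc}$ to a field $\xi$ with $|\xi|\le1$ and $\p\xi=F(\xi)$. In particular $\xi$ is $C^1$. By Lemma \ref{hull}(ii) and the bound $|df_j|_{\hg_j}<1$, we may also assume that $f_j-f_j(x_j)$ converges, locally uniformly off $Y_j$, to a function $f_\infty$. It satisfies $f_\infty(0)=0$ and $df_\infty=\xi$.

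The function $s=1-|\xi|^2$ satisfies $ds=-2s^{3/2}\xi$. So it vanishes identically or nowhere. In the first case $\xi$ is a constant unit vector. In the second case $\p(s^{-1/2}\xi)=I$. Thus either
\begin{equation}\label{alt}
f_\infty\text{ is linear with unit gradient, or }\ f_\infty=\sqrt{1+|y-y_0|^2}+{\rm const}.
\end{equation}

Next we locate the center. The sphere $S_{r_j'}$ is not contained in $Z_j$ for large $j$. Otherwise every outgoing radial line from it would meet $\p Z_j$, and $|\p Z_j|$ could not tend to zero. So there are points to which \eqref{alt} applies. In both cases of \eqref{alt}, $f_\infty$ is unbounded above. By \eqref{neg}, the values of $f_j$ at these points tend to $-\infty$.

Now choose $x_j\in K_j\setminus Z_j$ with $f_j(x_j)\le\inf_{K_j\setminus Z_j}f_j+1/j$. The infimum is finite by Theorem \ref{main}(i), and we have just seen that it tends to $-\infty$. The $\hg_j$-distance from $x_j$ to $U_j\setminus K_j$ is at least $|f_j(x_j)|-1$. Hence \eqref{alt} applies at $x_j$. This time $f_\infty$ has a minimum at the origin, so
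$$f_\infty=\sqrt{1+|y|^2}-1 .$$
The limit is the same for every subsequence, so the whole sequence converges.

It remains to make the convergence of gradients uniform. Let $\eta_j=|\xi_j-df_\infty|$. By \eqref{ode},
$$\int_{B_\rho\setminus Y_j}\big(\eta_j+|d\eta_j|\big)\to0\qquad\text{for every }\rho .$$
Choose $\rho_j\to\infty$ so slowly that $\delta_j\rho_j^2\to0$, $u_j^{-1}(B_{2\rho_j}\setminus Y_j)\subset K_j$, and
$$\rho_j^3\int_{B_{2\rho_j}\setminus Y_j}\big(\eta_j+|d\eta_j|\big)\to0 .$$
Let $\chi_j$ be a cutoff supported in $B_{2\rho_j}$, equal to $1$ on $B_{\rho_j}$, with $|d\chi_j|\le1$. By the coarea formula, $\chi_j\eta_j$ has a regular value $t_j\in(0,\rho_j^{-3})$ whose level set in $\R^3\setminus Y_j$ has area tending to zero.

Apply Lemma \ref{hull}(i) to $Y_j\cup\{\chi_j\eta_j\ge t_j\}$, and call the result $Y_j'$. Replace $G_j$ by $u_j^{-1}(\R^3\setminus Y_j')$, and enlarge $Z_j$ accordingly. As in Step 4 of the proof of Theorem \ref{main}, we still have $|\p Z_j|\to0$. Part (i) is unaffected.

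Recall that $g_j=\hg_j-df_j^2$ and $b=g_0-df_\infty^2\ge(1+|y|^2)^{-1}g_0$. On $B_{\rho_j}\setminus Y_j'$ we therefore have
$$|g_j-b|_b\le C(\delta_j+\rho_j^{-3})(1+\rho_j^2)\to0 .$$
Replace $x_j$ by a point outside the new $Z_j$ with $u_j(x_j)\to0$. A path from $x_j$ in $M_j\setminus Z_j$ which leaves $u_j^{-1}(B_{\rho_j})$ has $g_j$-length tending to infinity. Hence Lemma \ref{hull}(ii) for the metric $b$, together with ${\rm Vol}(Y_j')\to0$, gives the stated convergence.

(iii) Pull back $v_j$ by $\iota_j$ and extend it by zero to $\iota_j^{-1}(Z_j)$. We have $|v_j|<1$, $w_j\ge1$ and $|\p Z_j|\to0$. By \eqref{hypint} and compactness in $BV$, a subsequence converges in $L^1_{loc}$ to a solution of
$$\nabla v=g-v\otimes v .$$
This solution is smooth, and \eqref{hypint} also gives $R_g=-6$. Differentiating the equation yields
$$R(\xi,\xi')v=\la\xi,v\ra\xi'-\la\xi',v\ra\xi .$$
Where $v\ne0$, this says that $v$ is an eigenvector of the Ricci tensor and that all planes containing $v$ have curvature $-1$. Since $R_g=-6$, the plane orthogonal to $v$ has curvature $-1$ as well. The equation prevents $v$ from vanishing on an open set, so $g$ is hyperbolic.
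\end{proof}

The weight $w_j$ in \eqref{hypint} is $\cosh d$ in the model, where $d$ is the distance from the center. So the integral estimate improves as one moves outward. The coordinates $u_j$ do not, because the error in $\hg_j$ is multiplied by $w_j^2$ on passing to $g_j$. We do not know whether $Z_j$ can be chosen so that the Gromov-Hausdorff convergence in Theorem \ref{hyp}(ii) holds at every sequence of base points.

\end{document}
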